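\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{times}
\usepackage{fullpage}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\sh}{{\mathscr H}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\se}{{\mathscr E}}
\newcommand{\di}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\lc}{\operatorname{cap}}
\newcommand{\cc}{\operatorname{Cap}}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}
\newtheorem{m-cor}[thm]{\sc Corollary}
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{d-thm}[lem]{\sc Theorem}
\newtheorem{prop}[lem]{\sc Proposition}
\newtheorem{cor}[lem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{ex}[lem]{\sc Example}

\title{Bergman completeness of Riemann surfaces of finite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

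\begin{abstract}
We characterize, by means of logarithmic capacity, the plane domains and the open Riemann surfaces of finite genus whose Bergman metric is complete. This settles Kobayashi's completeness problem for such surfaces. We also compute the Bergman metric of every plane domain up to absolute constants, and we show that the Bergman distance dominates Wiener's integral, which proves a conjecture of B.-Y. Chen. The method is to treat an arbitrary point as a puncture, open it into a cylinder, and cut functions there with the estimate of Donnelly, Fefferman and Ohsawa.
\end{abstract}

\maketitle

\section*{Introduction}

For a Riemann surface $X$, let $\sh^2(X)$ be the Hilbert space of holomorphic $1$-forms $F$ with $\|F\|^2:=\frac i2\int_X F\wedge\bar F<\infty$. Writing $F=f\,dz$ in a local coordinate, set
\[
K(z):=\sup_{\|F\|\le1}|f(z)|^2,\qquad M(z):=\sup_{\|F\|\le 1,\ f(z)=0}|f'(z)|^2,\qquad b(z):=\sqrt{M(z)/K(z)} .
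\]
Then $K$ is the Bergman kernel on the diagonal and $b(z)|dz|$ is the Bergman metric. We write $d$ for its distance function. In 1959 Kobayashi \cite{K} asked which domains are complete in this metric. As far as we know, no necessary and sufficient condition has been found even for bounded domains in $\C$; see \cite{JP} for an account of the problem.

Here we give such a condition for all open Riemann surfaces of finite genus. Such a surface $X$ is a domain in a compact Riemann surface $Y$. If $Y-X$ is polar then $\sh^2(X)=\sh^2(Y)$, so the Bergman metric, if it exists, is incomplete. We therefore assume that $Y-X$ is not polar.

Fix a coordinate at a point of $\di X$. Let $B(z,t)$ be the disk with center $z$ and radius $t$, let $\lc$ denote logarithmic capacity, and put
\[
\kappa(z,t):=\lc\big(\bar B(z,t)-X\big),\qquad \ell(z,t):=\log\frac1{\kappa(z,t)},\qquad
\gamma(z):=\int_0^r\frac{dt}{t^5\,\ell(z,t)} .
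\]
Here $1/\infty=0$, and $r\le 1/4$ is small enough that the disks lie in the chart. For plane sets we take $r=1/4$. Changing $r$ changes $\gamma$ by a bounded function. Our answer to Kobayashi's question reads as follows.

\begin{thm}\label{main}
Let $X$ be a domain with non-polar complement in a compact Riemann surface $Y$, and let $\sigma:[0,1)\to X$ be a piecewise $C^1$ path that eventually leaves every compact subset of $X$. Then $\sigma$ has finite Bergman length if and only if
\begin{enumerate}
\item[(i)] $\sigma$ converges in $Y$ to a point $\zeta\in\di X$, and
\item[(ii)] in one, and then in every, coordinate at $\zeta$, the integral $\int\sqrt{1+\gamma}\,|dz|$ over a tail of $\sigma$ is finite.
\end{enumerate}
Thus $X$ is Bergman complete if and only if this integral diverges along every path that tends to a boundary point.
\end{thm}

The metrics $b|dz|$ and $\sqrt{1+\gamma}\,|dz|$ have the same paths of finite length, but they are not comparable. Our second theorem determines $b$ itself. For a compact set $F\subset\C$ define the Wiener sum
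\[
W(F):=\sum_{j\in\Z}\frac{4^j}{\log(2^{j+1}/\lc F_j)},\qquad F_j:=F\cap\{2^{j-1}\le|y|\le2^j\}.
\]
For $z$ in an open set $\Omega$, let $E_z:=\{(x-z)^{-1}\ ;\ x\in\p^1-\Omega\}$, and consider the Chebyshev problems
\[
T_n(z):=\inf\{W(q(E_z))\ ;\ q\text{ a monic polynomial of degree }n\}.
\]
The symbols $\lesssim$ and $\asymp$ hide absolute constants unless we say otherwise.

\begin{thm}\label{metric}
For every domain $\Omega\subset\C$ with non-polar complement and every $z\in\Omega$,
\[
K(z)\asymp T_1(z),\qquad M(z)\asymp T_2(z),\qquad\text{and hence}\qquad b(z)^2\asymp\frac{T_2(z)}{T_1(z)} .
\]
\end{thm}

The third theorem compares the Bergman distance with the integral in Wiener's test for regularity.

\begin{thm}\label{dist}
There is an absolute constant $C$ with the following property. If $\Omega\subset\C$ is a domain of diameter at most $1/2$, $a\in\di\Omega$, and $z,z'\in\Omega$ satisfy $|z'-a|\le|z-a|$, then
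\[
d(z,z')\ge\frac1C\int_{|z'-a|}^{|z-a|}\frac{dt}{t\,\ell(a,t)}-C .
\]
\end{thm}

\begin{m-cor}\label{chen}
Let $\Omega\subset\C$ be a bounded domain with boundary distance $\delta$, and let $z_0\in\Omega$. Fix $\ve>0$ and $0<\lambda<1$, and set $\mathcal N_\beta(a,n):=\{1\le k\le n\ ;\ \kappa(a,\lambda^k)\ge\ve\lambda^{\beta k}\}$. The following hold for some $c>0$ and all $z$ near $\di\Omega$.
\begin{enumerate}
\item[(a)] If $\displaystyle\liminf_{n\to\infty}\frac1{\log n}\inf_{a\in\di\Omega}\sum_{k\in\mathcal N_\beta(a,n)}\frac1k>0$ for some $\beta>1$, then $d(z_0,z)\ge c\log|\log\delta(z)|$.
\item[(b)] If $\displaystyle\liminf_{n\to\infty}\frac1n\inf_{a\in\di\Omega}\#\mathcal N_1(a,n)>0$, then $d(z_0,z)\ge c|\log\delta(z)|$.
\end{enumerate}
\end{m-cor}

We now compare these results with earlier work.

\begin{enumerate}
\item[(a)] Bounded hyperconvex domains are Bergman complete, by B\l ocki--Pflug \cite{BlP} and Herbort \cite{Her}. In the plane, Chen \cite{C1} showed that it suffices that $K\to\infty$ at the boundary. Zwonek characterized the latter property by capacity \cite{Z2}, and showed that it is not necessary \cite{Z1}.

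\item[(b)] The work closest to Theorem \ref{main} is that of Pflug--Zwonek \cite{PZ} and Jucha \cite{J}. The function $\gamma$ comes from \cite{PZ}, where it is shown to control $\sup_{\|f\|\le1}|f'(z)|^2$ up to a logarithmic factor. Jucha characterized completeness for a class of Zalcman domains, which are disks with a sequence of disks removed along a ray. In Section \ref{wiener} we extend his series test to all boundary points that are vertices of interior sectors, and show that no test of that kind holds in general.

\item[(c)] Theorem \ref{metric} does for the Bergman metric what the estimate of Beardon and Pommerenke \cite{BP} does for the Poincar\'e metric. The estimates for $b$ known to us either need hypotheses on the boundary or are not two-sided; see \cite{PZ,Zh}.

\item[(d)] The hypotheses in Corollary \ref{chen} are Chen's weak capacity density conditions. Under them he proved the bounds $\log\log|\log\delta|$ and $|\log\delta|/\log|\log\delta|$ respectively, and he conjectured (a); see \cite[Theorem 1.9]{C2} and the remarks after it. His argument, like those of \cite{DO,B1}, rests on plurisubharmonic weights with a logarithmic pole. For recent bounds under quantitative hyperconvexity, see \cite{CX,Zh}.
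\end{enumerate}

Our method comes from Varolin's work \cite{V} on interpolation in finite Riemann surfaces. There the problem is localized to the ends of the surface, a puncture is blown up into a flat cylinder, and local solutions are glued by the Donnelly--Fefferman--Ohsawa estimate for the Poincar\'e metric $\omega_P$ of the punctured disk. Our surfaces need not have punctures, but we may puncture a surrounding disk at any boundary point. Lebesgue measure is then $e^{-\varphi}\omega_P$ with $i\di\dbar\varphi=4\omega_P$, which is the borderline case in \cite[\S3.2]{V}. The estimate lets us cut a holomorphic function across the cylinder, with an error that is holomorphic on the whole cylinder away from the cut, including the part outside $X$. This gives Theorem \ref{dist} and half of Theorem \ref{main}. For Theorem \ref{metric} we open cylinders at the zeros of $q$, and the main new step is to locate these zeros by a fixed point argument.

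Section \ref{background} collects the tools, and Section \ref{metric-section} proves Theorem \ref{metric}. Theorem \ref{main} is proved for bounded plane sets in Section \ref{plane} and in general in Section \ref{general}. Section \ref{dist-section} contains the distance estimates, and Section \ref{wiener} discusses Wiener tests. We make no claim about infinite genus or higher dimension.

\section{Background}\label{background}

For an open set $\Omega\subset\C$, not necessarily connected, we regard $\sh^2(\Omega)$ as a space of functions. Integrals with no measure indicated are with respect to area. A \emph{test function} is a continuous, compactly supported function in $W^{1,2}$. By radial mollification, each infimum below is unchanged if we allow only smooth test functions. We often use the identity $\int|\nabla u|^2=4\int|u_{\bar w}|^2$ for test functions $u(w)$.

\subsection{Kobayashi's embedding}
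On a Riemann surface with a Green's function, $K$ and $b$ are positive \cite{CZ}. Let $\Omega\subset\C$ be bounded and open, and let $k_z\in\sh^2(\Omega)$ represent evaluation at $z$. Along a path $\sigma$, multiply $k_{\sigma(t)}/\|k_{\sigma(t)}\|$ by a unimodular factor to get unit vectors $e(t)$ with $\dot e\perp e$. The component of $\di k_z/\di\bar z$ orthogonal to $k_z$ has norm $\sqrt{M(z)}$. Hence, as in \cite{K},
\begin{equation}\label{lift}
\|\dot e(t)\|=b(\sigma(t))|\dot\sigma(t)|\qquad\text{and}\qquad|\langle f,e(t)\rangle|=\frac{|f(\sigma(t))|}{\sqrt{K(\sigma(t))}} .
\end{equation}
In particular,
\begin{equation}\label{lip}
\left|\frac{|f(z)|}{\sqrt{K(z)}}-\frac{|f(z')|}{\sqrt{K(z')}}\right|\le\|f\|\,d(z,z').
\end{equation}

\subsection{Capacity}
See \cite{L,R} for the following facts. An $L$-Lipschitz map multiplies logarithmic capacity by at most $L$. For a monic polynomial $q$ of degree $n$ one has $\lc q^{-1}(G)=(\lc G)^{1/n}$.

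For a compact subset $F$ of a disk $B$, let $\cc(F,B)$ be the infimum of $\int|\nabla\phi|^2$ over test functions $\phi:B\to[0,1]$ equal to $1$ near $F$. It is countably subadditive in $F$, and $2\pi/\cc(F,B)$ is the least Green energy of a probability measure on $F$. On $\bar B(a,R/2)$, the Green's function of $B(a,R)$ differs from $\log(R/|x-y|)$ by at most $\log\frac43$. Therefore
\begin{equation}\label{cap}
\cc(F,B(a,R))\asymp\frac1{\log(R/\lc F)},\qquad F\subset\bar B(a,R/2).
\end{equation}

\subsection{Cutting at a puncture}
Fix $a\in\C$. The coordinates $x-a=e^{-s+i\vartheta}$ turn $B(a,1)-\{a\}$ into the half-cylinder $\{s>0\}$. The $\dbar$-estimate in the next proof is the Donnelly--Fefferman--Ohsawa estimate on the punctured disk \cite{DF}, \cite[\S1.4]{V}, for the borderline weight. In this case it follows from Hardy's inequality.

\begin{lem}\label{cut}
Let $\Omega\subset B(a,1)$ be open, $f\in\sh^2(\Omega)$ and $S\ge1$. Let $\chi$ be $0$ for $s\le S$, $1$ for $s\ge2S$, and linear in $s$ in between. There is $u\in L^2(B(a,1))$ such that
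\begin{enumerate}
\item[(a)] $\chi f-u$ is holomorphic in $\Omega$,
\item[(b)] $u$ is holomorphic in the disk $B(a,e^{-2S})$ and in the annulus $\{e^{-S}<|x-a|<1\}$, and
\item[(c)] $\int_{B(a,1)}|u|^2\le16\int_{\Omega\cap\{S<s<2S\}}|f|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\phi\in C_c^\infty(B(a,1))$, Hardy's inequality in the variable $s$ gives
\[
\int\frac{|\phi|^2}{|x-a|^2s^2}\le4\int|\nabla\phi|^2=16\int|\phi_{\bar x}|^2 .
\]
Let $h=f\chi_{\bar x}$ on $\Omega$ and $h=0$ elsewhere. Since $|\chi_{\bar x}|\,|x-a|\,s\le1$, we get
\[
\Big|\int h\phi\Big|^2\le16\int_{\Omega\cap\{S<s<2S\}}|f|^2\cdot\int|\phi_{\bar x}|^2 .
\]
The Hahn--Banach theorem yields a solution of $u_{\bar x}=h$ in $B(a,1)$ satisfying (c). Properties (a) and (b) follow from the equation.
\end{proof}

As $S\to\infty$ we have $\|\chi f-u\|\to0$, while $f-(\chi f-u)$ equals $u$ near $a$. We recover the following fact, which goes back to Hedberg \cite{He} and was proved by a $\dbar$-argument in \cite{C1}.

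\begin{cor}\label{dense}
If $\Omega\subset B(a,1)$, the functions that are bounded near $a$ are dense in $\sh^2(\Omega)$.
\end{cor}

\subsection{Duality}
For a compact set $F\subset\C$ and a polynomial $p$, set
\[
\se(p,F):=\inf\Big\{\int_\C|\nabla u|^2\ ;\ u\text{ a complex test function},\ u=p\text{ near }F\Big\}.
\]
Write $K^{(1)}(z):=\sup_{\|f\|\le1}|f'(z)|^2$. The next lemma is a form of the duality used by Havin \cite{Ha} and Hedberg \cite{He}.

\begin{lem}\label{dual}
Let $\Omega\subset\p^1$ be open and $z\in\Omega\cap\C$. Then $4\pi^2K(z)=\se(p,E_z)$ for every monic $p$ of degree $1$, and
\[
4\pi^2K^{(1)}(z)=\se(w^2,E_z),\qquad4\pi^2M(z)=\inf\{\se(p,E_z)\ ;\ p\text{ monic of degree }2\}.
\]
\end{lem}

\begin{proof}
Put $w=(x-z)^{-1}$ and $f\,dx=g\,dw$. This identifies $\sh^2(\Omega)$ isometrically with $\sh^2(\C-E_z)$, and $g=-f(z)w^{-2}-f'(z)w^{-3}-\cdots$ near $\infty$. Let $L_p(f):=-\frac1{2\pi i}\oint pg\,dw$, integrated over a large circle. Then $L_1=0$, $L_w(f)=f(z)$ and $L_{w^2}(f)=f'(z)$.

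Let $u$ be a smooth test function equal to $p$ near $E_z$. Stokes' theorem, applied to $(p-u)g\,dw$, gives $L_p(f)=\frac1\pi\int g\,u_{\bar w}$. By Weyl's lemma, the annihilator of $\sh^2(\C-E_z)$ in $L^2$ is the closure of $\{\phi_{\bar w}\ ;\ \phi\in C_c^\infty(\C-E_z)\}$. Hence $\pi\|L_p\|=\inf_\phi\|(u+\phi)_{\bar w}\|$, that is, $4\pi^2\|L_p\|^2=\se(p,E_z)$. Finally, the norm of $L_{w^2}$ on the kernel of $L_w$ is $\inf_\alpha\|L_{w^2}+\alpha L_w\|$.
\end{proof}

\section{The Bergman metric of a plane domain}\label{metric-section}

\subsection{Capacity on the cylinder}
For compact $F\subset\C$ define
\[
\sC(F):=\inf\Big\{\int|y|^2|\nabla\psi|^2\ ;\ \psi:\C\to[0,1]\text{ a test function},\ \psi=1\text{ near }F\Big\}.
\]
On the cylinder $\C^*$ this is a Dirichlet integral with an exponential weight. The weight decouples the unit segments of the cylinder, in the following sense.

\begin{lem}\label{cyl}
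$\sC(F)\asymp W(F)$.
\end{lem}

\begin{proof}
Let $B_j:=B(0,2^{j+1})$. By \eqref{cap}, $W(F)\asymp\sum4^j\cc(F_j,B_j)$. Choose cutoffs $0\le\theta_j\le1$, equal to $1$ near $\{2^{j-1}\le|y|\le2^j\}$, supported in $A_j:=\{2^{j-2}<|y|<2^{j+1}\}$, with $|\nabla\theta_j|\lesssim2^{-j}$.

If $\psi$ competes for $\sC(F)$, then $\theta_j\psi$ competes for $\cc(F_j,B_j)$. Hence
\[
4^j\cc(F_j,B_j)\lesssim\int_{A_j}\big(|y|^2|\nabla\psi|^2+\psi^2\big).
\]
Integration by parts gives $\int\psi^2=-\int\psi\,y\cdot\nabla\psi$, so $\int\psi^2\le\int|y|^2|\nabla\psi|^2$. Summing over $j$ gives $W\lesssim\sC$.

Conversely, let $\phi_j$ compete for $\cc(F_j,B_j)$, with $\phi_j=0$ if $F_j$ is empty. Poincar\'e's inequality in $B_j$ gives $\int|\nabla(\theta_j\phi_j)|^2\lesssim\int|\nabla\phi_j|^2$. Let $\eta_m$ be a cutoff equal to $1$ near $\bar B(0,2^{-m})$, with $\int|y|^2|\nabla\eta_m|^2\lesssim4^{-m}$. The maximum of $\eta_m$ and the functions $\theta_j\phi_j$, $j>-m$, competes for $\sC(F)$. So $\sC(F)\lesssim4^{-m}+\sum_{j>-m}4^j\int|\nabla\phi_j|^2$. Minimize over the $\phi_j$ and let $m\to\infty$.
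\end{proof}

\subsection{The upper bound}
Let $q$ be a polynomial of degree $n\ge1$, and let $\psi$ be a smooth competitor for $\sC(q(F))$. The function $u=q\cdot(\psi\circ q)$ equals $q$ near $F$, and
\[
4\int|u_{\bar w}|^2=\int|q|^2|\nabla(\psi\circ q)|^2=n\int|y|^2|\nabla\psi|^2 .
\]
Thus
\begin{equation}\label{upper}
\se(q,F)\le n\,\sC(q(F)).
\end{equation}
With Lemmas \ref{dual} and \ref{cyl}, this gives $K\lesssim T_1$ and $M\lesssim T_2$.

\subsection{The lower bound}
Inequality \eqref{upper} cannot be reversed for a given $q$, since its left side does not depend on the constant term of $q$. We shall reverse it after moving the zeros. Write $u_B$ for the mean of $u$ over a disk $B$.

\begin{lem}\label{osc}
Let $u$ be smooth on $\C$ with $\int|\nabla u|^2\le1$. Fix $a\in\C$, $\rho>0$ and $0\le\mu\le1$, and put $\tau:=|w-a|/\rho$ and $N:=1+\mu\tau$. Then
\[
\int_{\{|u-u_{B(a,\rho)}|\ge\tau N/12\}}\frac{N^2}{\rho^2}\lesssim1 .
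\]
\end{lem}

\begin{proof}
By the Sobolev--Poincar\'e inequality, the mean of $|u-u_B|^4$ over any disk $B$ is bounded by an absolute constant. Comparing means along a chain of nested disks whose radii at most double, we get
\begin{equation}\label{chain}
|u_B-u_{B'}|\lesssim\log(2t'/t)\quad\text{for disks $B\subset B'$ of radii $t$ and $t'$}.
\end{equation}
Hence $\int_{\{\tau\le2^k\}}|u-u_{B(a,\rho)}|^4\lesssim k^44^k\rho^2$ for $k\ge1$. On the shell $2^{k-1}<\tau\le2^k$ we have $N\asymp N_k:=1+\mu2^k$. By Chebyshev's inequality, this shell contributes at most a constant times
\[
\frac{N_k^2}{\rho^2}\cdot\frac{k^44^k\rho^2}{(2^kN_k)^4}\le k^44^{-k}.
\]
The disk $\tau\le1$ contributes at most $4\pi$.
\end{proof}

\begin{prop}\label{zeros}
Let $F\subset\C$ be compact and nonempty, let $p$ be monic of degree $n\in\{1,2\}$, and let $u$ be a smooth test function equal to $p$ near $F$. Then there is a monic $q$ of degree $n$ with $\sC(q(F))\lesssim\int|\nabla u|^2$.
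\end{prop}

\begin{proof}
Replace $u(w)$ and $p(w)$ by $\lambda^{-n}u(\lambda w+w_0)$ and $\lambda^{-n}p(\lambda w+w_0)$, where $\lambda>0$, and transform $F$ and $q$ accordingly. This multiplies both sides of the assertion by $\lambda^{-2n}$. After also subtracting a constant from $u$ and $p$, we may assume that $p=w^n$, that $u$ is smooth and bounded, and that $\int|\nabla u|^2=1$.

We claim that there is a monic $q$ of degree $n$ such that, with $v:=u+q-p$,
\begin{equation}\label{goal}
\int_\Sigma\big(|q'|^2+|\nabla v|^2\big)\lesssim1,\qquad\text{where }\Sigma:=\{|v|\ge|q|/2\}.
\end{equation}

\smallskip\noindent\emph{Case 1: $n=1$.} The map $a\mapsto u_{B(a,1)}$ is continuous and bounded, so by Brouwer's theorem it has a fixed point $a$. Take $q=w-a$. Then $v=u-u_{B(a,1)}$, and \eqref{goal} follows from Lemma \ref{osc} with $\rho=1$ and $\mu=0$.

\smallskip
For $n=2$, put $m:=u_{B(0,1)}$ and $R:=|m|^{1/2}$. Let $R_0\ge9$ be an absolute constant, to be fixed in Case 3.

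\smallskip\noindent\emph{Case 2: $n=2$ and $R\le R_0$.} Take $q=w^2$, so that $v=u$. At points of $\Sigma$ with $|w|\ge2R_0$ we have $|u-m|\ge|w|^2/4\ge|w|(1+|w|)/8$. So \eqref{goal} follows from Lemma \ref{osc} with $a=0$ and $\rho=\mu=1$.

\smallskip\noindent\emph{Case 3: $n=2$ and $R>R_0$.} Let $\rho=1/R$. For $|a|\le2R$, both $B(a,\rho)$ and $B(0,1)$ lie in $B(0,3R)$, so \eqref{chain} gives $|u_{B(a,\rho)}-m|\lesssim\log R$. The two branches $g_\pm$ of the square root on $B(m,R^2/2)$ satisfy $|g_\pm'|\le1/R$. Hence, if $R_0$ is large, the maps $a\mapsto g_\pm(u_{B(a,\rho)})$ are defined on $\bar B(0,2R)$ and send it into $B(g_\pm(m),1)\subset B(0,2R)$. Their fixed points $a_\pm$ satisfy
\[
a_\pm^2=u_{B(a_\pm,\rho)},\qquad|a_++a_-|\le2,\qquad2R-2\le|a_+-a_-|\le2R+2 .
\]
Take $q=(w-a_+)(w-a_-)$. The affine function $q-p$ has the value $-a_\pm^2$ at $a_\pm$. So for either sign,
\[
v=u-u_{B(a_\pm,\rho)}-(a_++a_-)(w-a_\pm).
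\]

By symmetry it suffices to treat the half-plane $|w-a_+|\le|w-a_-|$. Use the notation of Lemma \ref{osc} with $a=a_+$ and $\mu=R^{-2}$, so that $N/\rho=R+|w-a_+|$. In this half-plane $|w-a_-|\ge\max(|w-a_+|,R-1)$. It follows that
\[
|q|\ge\frac{\tau N}3,\qquad|a_++a_-|\,|w-a_+|\le\frac{|q|}4,\qquad|q'|\le\frac{3N}\rho,\qquad|\nabla v|\le|\nabla u|+\frac N\rho .
\]
At points of $\Sigma$, the first two inequalities give $|u-u_{B(a_+,\rho)}|\ge|q|/4\ge\tau N/12$. Lemma \ref{osc} and the last two inequalities then give \eqref{goal}. The claim is proved.

\smallskip
The set $\Sigma$ is bounded, because $u$ is bounded and $\deg(q-p)<n$. Away from the zeros of $q$ define
\[
\phi:=\min\Big(1,\Big(\frac{2|v|}{|q|}-1\Big)_+\Big).
\]
Then $\phi=0$ off $\Sigma$, and $\phi=1$ near $F$, where $v=q$. Since $|v|\le|q|$ wherever $\phi<1$, we have $|q||\nabla\phi|\le2|\nabla v|+2|q'|$ almost everywhere. So $\int|q|^2|\nabla\phi|^2\lesssim1$ by \eqref{goal}.

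For $y\ne0$ put $\psi(y):=\max_{q(w)=y}\phi(w)$. This function is continuous, and it is locally Lipschitz off the critical value of $q$. Almost everywhere, $|\nabla\psi(y)|^2\le\sum_{q(w)=y}|\nabla\phi(w)|^2|q'(w)|^{-2}$. Hence
\[
\int|y|^2|\nabla\psi|^2\le\int|q|^2|\nabla\phi|^2\lesssim1 .
\]
Let $\eta$ be a fixed cutoff equal to $1$ near $0$. Since $q$ is an open map, $\max(\psi,\eta)$ is a test function equal to $1$ near $q(F)$. Thus $\sC(q(F))\lesssim1$.
\end{proof}

Proposition \ref{zeros} and Lemmas \ref{dual} and \ref{cyl} give $T_1\lesssim K$ and $T_2\lesssim M$. Theorem \ref{metric} is proved. \qed

\section{Completeness in a bounded plane set}\label{plane}

Throughout this section $\Omega\subset\C$ is open, of diameter at most $1/2$. We prove the following case of Theorem \ref{main}.

\begin{d-thm}\label{plane-thm}
A piecewise $C^1$ path $\sigma:[0,1)\to\Omega$ has finite Bergman length if and only if $\int_\sigma\sqrt{1+\gamma}\,|dz|<\infty$.
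\end{d-thm}

Testing with the functions $1$ and $(x-z)k_z(x)$ shows that
\begin{equation}\label{trivial}
K\ge1\qquad\text{and}\qquad b\ge2 .
\end{equation}

\subsection{Kernels and capacity}
The lower bounds in the next proposition are known \cite{Z2,PZ}. We derive them by Maz'ya's truncation method \cite{Ma}.

\begin{prop}\label{kernels}
For $z\in\Omega$ and $0<t\le1/4$ we have $K(z)\gtrsim\dfrac1{t^2\ell(z,t)}$. Moreover,
\[
\gamma(z)\lesssim K^{(1)}(z)\lesssim1+\int_0^{1/4}\frac{dt}{t^5\log(2t/\kappa(z,t))} .
\]
\end{prop}

\begin{proof}
Let $n\in\{1,2\}$, let $u$ compete for $\se(w^n,E_z)$, and view $u$ as a function of $x=z+1/w$. Its Dirichlet integral is unchanged, and $u=(x-z)^{-n}$ near $\C-\Omega$, which contains $\{|x-z|\ge1/2\}$. So for $t\le1/4$ the function $\min(1,(4t^n|u|-2)_+)$ competes for $\cc(\bar B(z,t)-\Omega,B(z,1))$. By \eqref{cap},
\[
\frac1{\ell(z,t)}\lesssim t^{2n}\int_{\{1/2<t^n|u|<3/4\}}|\nabla u|^2 .
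\]
For $n=1$ this is the bound for $K$, by Lemma \ref{dual}. For $n=2$, multiply by $t^{-5}$ and integrate in $t$. Fubini's theorem gives $\gamma(z)\lesssim\int|\nabla u|^2$, so $\gamma\lesssim K^{(1)}$.

For the upper bound, let $F$ be the image of $\p^1-\Omega$ under $x\mapsto(x-z)^{-2}$. By \eqref{upper} and Lemmas \ref{dual} and \ref{cyl}, $K^{(1)}(z)\lesssim W(F)$. The terms of $W(F)$ with $j<6$ have bounded sum. For $j\ge6$ put $t_j=2^{-j/2}$. The set $F_j$ is the image of $\{t_j\le|x-z|\le\sqrt2\,t_j\}-\Omega$, on which the map is $2t_j^{-3}$-Lipschitz. So for $\sqrt2\,t_j\le t\le2t_j$,
\[
\log\frac{2t}{\kappa(z,t)}\le\log4+\log\frac{2^{j+1}}{\lc F_j}\le3\log\frac{2^{j+1}}{\lc F_j}.
\]
Thus the $j$-th term of $W(F)$ is at most a constant times the part of the stated integral over $[\sqrt2\,t_j,2t_j]$. These intervals partition $(0,1/4]$.
\end{proof}

\subsection{Sufficiency}
The two bounds for $K^{(1)}$ are not comparable in general, but they are comparable along the paths that concern us. Suppose that $\sigma$ is not constant and $I:=\int_\sigma\sqrt{1+\gamma}\,|dz|<\infty$. We claim that there is $t_0>0$ with
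\begin{equation}\label{small}
\kappa(z,t)\le t^2\qquad\text{for all $z$ on $\sigma$ and all }t\le t_0 .
\end{equation}
Indeed, let $t<1/12$ be less than half the diameter of $\sigma$, and suppose $\kappa(z,t)>t^2$ at a point $z$ of $\sigma$. For $z'\in\Omega\cap B(z,t)$ and $2t\le t'\le3t$ we have $\kappa(z',t')>t^2$. Hence $\gamma(z')\gtrsim t^{-4}/\log(1/t)$. The part of $\sigma$ in $B(z,t)$ has Euclidean length at least $t$, so $I\gtrsim t^{-1}(\log\frac1t)^{-1/2}$. This bounds $t$ from below, and proves \eqref{small}.

When $\kappa\le t^2$ we have $\log(2t/\kappa)\ge\frac12\log(1/\kappa)$. By Proposition \ref{kernels}, $K^{(1)}\le C_\sigma(1+\gamma)$ on $\sigma$. Since $b^2\le K^{(1)}/K\le K^{(1)}$, the Bergman length of $\sigma$ is finite.

\subsection{Necessity}
Suppose $\sigma$ has finite Bergman length. We first show that $K$ is bounded on $\sigma$, by the argument of \cite{K,C1}; see also \cite{J}. By \eqref{trivial}, $\sigma$ converges to some $\zeta\in\bar\Omega$. By \eqref{lift}, $e(t)$ converges in norm to a unit vector $e$. If $K$ were unbounded on $\sigma$, then \eqref{lift} would show that $e$ is orthogonal to every $f\in\sh^2(\Omega)$ that is bounded near $\zeta$. This contradicts Corollary \ref{dense}.

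Now let $\|f\|\le1$. The function $f-f(z)$ vanishes at $z$. Its norm is at most $1+\sqrt{K(z)}$, because $\Omega$ has area less than $1$. Hence
\[
\gamma\lesssim K^{(1)}\le M(1+\sqrt K)^2=b^2K(1+\sqrt K)^2 .
\]
With \eqref{trivial} and the boundedness of $K$, this gives $\sqrt{1+\gamma}\le C_\sigma b$ on $\sigma$. Theorem \ref{plane-thm} is proved. \qed

\section{Completeness in a general surface of finite genus}\label{general}

Let $X\subset Y$ be as in Theorem \ref{main}.

\subsection{Localization at the boundary}
Fix $\zeta\in\di X$ and any coordinate centered at $\zeta$. A countable union of polar sets is polar. So for a small enough coordinate disk $U=B(0,\rho)$, with $\rho\le1/4$, the domain $X':=X\cup U$ still has non-polar complement. Put $\Omega:=X\cap U$.

\begin{lem}\label{local}
There is $C>0$, depending on $X$ and $U$, such that $C^{-1}b_\Omega\le b_X\le Cb_\Omega$ on $X\cap B(0,\rho/4)$.
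\end{lem}

\begin{proof}
Restriction gives $K_X\le K_\Omega$ and $M_X\le M_\Omega$. For the reverse inequalities, let $f\in\sh^2(\Omega)$ and $z\in X\cap B(0,\rho/4)$. It suffices to find a form in $\sh^2(X)$, of norm at most $C\|f\|$, with the same $1$-jet at $z$ as $f\,dz$.

Take $\chi\in C_c^\infty(U)$ equal to $1$ on $B(0,\rho/2)$. Let $h=f\chi_{\bar z}$ on $\Omega$ and $h=0$ elsewhere. Since $X'$ has a Green's function, it satisfies the standard inequality
\[
\int_{\operatorname{supp}\chi}|\phi|^2\le C\|d\phi\|^2=2C\|\dbar\phi\|^2,\qquad\phi\in C_c^\infty(X').
\]
As in Lemma \ref{cut}, we obtain a $(1,0)$-form $v$ on $X'$ with $\dbar v=h\,d\bar z\wedge dz$ and $\|v\|\le C\|f\|$. It is holomorphic on all of $B(0,\rho/2)$, so its $1$-jet at $z$ has size at most $C\|f\|$.

Because $K_{X'}$ and $b_{X'}$ are positive, the $1$-jet map $\sh^2(X')\to\C^2$ is onto at each point of $\bar B(0,\rho/4)$. It depends continuously on the point, so it has uniformly bounded right inverses there. Choose $V\in\sh^2(X')$ with the same $1$-jet as $v$ at $z$, and with $\|V\|\le C\|f\|$. Then $\chi f\,dz-v+V$ is the required form.
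\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{local}, \eqref{trivial} and the compactness of $\di X$, the Bergman metric of $X$ dominates a smooth metric of $Y$. So a path of finite Bergman length converges in $Y$. If the path leaves every compact subset of $X$, its limit lies in $\di X$.

Now let $\sigma$ converge to $\zeta\in\di X$, fix any coordinate at $\zeta$, and take $\Omega$ as above. By Lemma \ref{local}, a tail of $\sigma$ has finite length for $b_X$ if and only if it has finite length for $b_\Omega$. Near $\zeta$, the functions $\gamma$ of $X$ and of $\Omega$ differ by a bounded function. Thus Theorem \ref{plane-thm} shows that finite Bergman length is equivalent to (ii).

Finally, a Riemannian metric is complete exactly when every path that leaves all compact sets has infinite length. \qed

\section{Growth of the Bergman distance}\label{dist-section}

\subsection{Proof of Theorem \ref{dist}}
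We work on the cylinder at $a$, with $s(x)=\log(1/|x-a|)$. Put
\[
\ell(s):=\ell(a,e^{-s})\qquad\text{and}\qquad\nu(s,s'):=\int_s^{s'}\frac{d\tau}{\ell(\tau)} .
\]
The function $\ell$ is nondecreasing and $\ell(s)\ge s$. The integral in the theorem is $\nu(s(z),s(z'))$. Proposition \ref{kernels}, with $t=2e^{-s}$, provides an absolute constant $c_0>0$ such that
\begin{equation}\label{Klow}
K(x)\ge c_0e^{2s}/\ell(s)\qquad\text{whenever }3\le s\le s(x).
\end{equation}
Let $A\ge2$ be an absolute constant, to be chosen in Step 2, and put $s_*:=3+A/c_0$.

\smallskip\noindent\emph{Step 1. If $s_*\le s\le s(x)$ and $\nu(s,s(x))\ge1$, then $K(x)\ge Ae^{2s}$.}

Otherwise \eqref{Klow} gives $1/\ell(\tau)\le(A/c_0)e^{-2(\tau-s)}$ for $s\le\tau\le s(x)$. Also $1/\ell(\tau)\le1/s$. Integrating the geometric mean of these two bounds gives $\nu(s,s(x))\le\sqrt{A/(c_0s)}<1$, a contradiction.

\smallskip\noindent\emph{Step 2. Let $x,x'\in\Omega$, $s=s(x)$ and $s'=s(x')$. If $\nu(s_*,s)\ge1$ and $\nu(s,s')\ge2A+1$, then $d(x,x')\ge1/10$.}

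The hypotheses force $s_*<s<s'$ and $\ell(s)<\infty$. Put $S:=A\ell(s)\ge2s$. Then $\nu(s,2S)\le2S/\ell(s)=2A$. So $\nu(2S,s')\ge1$, and in particular $s'\ge2S+1$. Step 1 and \eqref{Klow} give
\begin{equation}\label{three}
K(x')\ge Ae^{4S},\qquad K(x)\ge A,\qquad K(x)\ge c_0Ae^{2s}/S .
\end{equation}
Apply Lemma \ref{cut} to $f=k_{x'}/\|k_{x'}\|$, and put $g:=\chi f-u$. Then $\|u\|\le4$ and $\|g\|\le5$.

Since $u$ is holomorphic in $B(a,e^{-2S})$ and $|x'-a|\le e^{-2S-1}$, we have $|u(x')|^2\lesssim e^{4S}$. To estimate $u(x)$, expand $u$ in a Laurent series in the annulus $\{e^{-S}<|y|<1\}$, where $y$ is the coordinate centered at $a$. The monomials are orthogonal there, and for $k\ge1$,
\[
\|y^{k-1}\|^2\asymp\frac1k,\qquad\|y^{-1}\|^2=2\pi S,\qquad\|y^{-k-1}\|^2\asymp\frac{e^{2kS}}k .
\]
By the Cauchy--Schwarz inequality, and since $S\ge2s\ge6$,
\[
|u(x)|^2\lesssim1+\frac{e^{2s}}S+e^{4s-2S}\lesssim1+\frac{e^{2s}}S .
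\]
By \eqref{three}, $|u|^2\lesssim K/A$ at both $x$ and $x'$. Fix $A$ so large that $|u|^2\le K/16$ at these points. As $\chi(x)=0$ and $\chi(x')=1$, we get
\[
|g(x')|\ge\tfrac34\sqrt{K(x')}\qquad\text{and}\qquad|g(x)|\le\tfrac14\sqrt{K(x)} .
\]
Now \eqref{lip} gives $d(x,x')\ge1/10$.

\smallskip\noindent\emph{Step 3.} We have $s(z)\ge\log2$, and $\nu(\log2,s_*)$ is bounded by an absolute constant. Starting from $s_0:=\max(s_*,s(z))$, mark as many levels $s_0<s_1<\dots<s_m\le s(z')$ as possible with $\nu(s_{j-1},s_j)=2A+1$. (If $s(z')<s_0$ there is nothing to prove.) A path from $z$ to $z'$ first reaches these levels in increasing order. By Step 2, its Bergman length between levels $s_j$ and $s_{j+1}$ is at least $1/10$ for $j\ge1$. So $d(z,z')\ge(m-1)/10$, which proves the theorem. \qed

\subsection{Thick pieces of the complement}
For part (b) of Corollary \ref{chen} we use Theorem \ref{metric}.

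\begin{prop}\label{thick}
For each $\ve>0$ there is $c_\ve>0$ with the following property. If $\Omega\subset\C$ is a domain and $\kappa(a,t)\ge\ve t$, then $b(z)\ge c_\ve/t$ for all $z\in\Omega$ with $2t\le|z-a|\le3t$.
\end{prop}

\begin{proof}
By scaling, assume $t=1$. Let $F\subset E_z$ be the image of $\bar B(a,1)-\Omega$. Then $F\subset\bar B(0,1)$ and $\lc F\ge\ve/16$. Let $q=(w-a_1)(w-a_2)$ with $|a_1|\le|a_2|=:R$, and let $G:=q(F)$. We claim that
\begin{equation}\label{G}
\sC(G)\ge c_\ve(1+R)^2 .
\end{equation}
We use Suita's inequality \cite{B2}: the Bergman kernel of $\p^1-G$ at $\infty$, in the coordinate $1/y$, is at least $(\lc G)^2/\pi$. With Lemma \ref{dual} and \eqref{upper}, it gives $\sC(G)\gtrsim(\lc G)^2$. Also $\lc G\ge(\lc F)^2$, since $F\subset q^{-1}(G)$. This proves \eqref{G} for $R\le8$.

If $R>8$ and $|a_1+a_2|\ge R/2$, then $|q(w)-q(w')|\ge\frac R4|w-w'|$ on $F$. So $\lc G\ge\frac R4\lc F$, and \eqref{G} follows again. In the remaining case $|a_1|\ge R/2$, so $R^2/4\le|q|\le2R^2$ on $F$. Subadditivity and \eqref{cap} give
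\[
W(G)\gtrsim R^4\cc(G,B(0,8R^2))\gtrsim\frac{R^4}{\log\big(8R^2/(\lc F)^2\big)}\ge c_\ve R^2 .
\]
By Lemma \ref{cyl}, this completes the proof of \eqref{G}.

Let $\psi$ be a smooth competitor for $\sC(q(E_z))$. Let $\theta$ be a standard cutoff equal to $1$ on $B(a_1,1)$ and supported in $B(a_1,2)$, and put $\phi:=\max(\psi\circ q,\theta)$. Then $(w-a_2)\phi$ competes for $\se(w-a_2,E_z)$. Outside $B(a_1,1)$ we have $|w-a_2|\le|q|$, so
\[
4\pi^2K(z)\le\int|w-a_2|^2|\nabla\phi|^2\lesssim\int|y|^2|\nabla\psi|^2+(1+R)^2 .
\]
By \eqref{G}, $K(z)\le C_\ve\sC(q(E_z))$. Taking the infimum over $q$ and using Theorem \ref{metric}, we obtain $K(z)\le C_\ve M(z)$.
\end{proof}

\subsection{Proof of Corollary \ref{chen}}
Dilation by a positive power of $\lambda$ preserves the hypotheses, so we may assume that $\Omega$ has diameter at most $1/2$. Let $a\in\di\Omega$ be nearest to $z$, and let $n$ be the largest integer with $\lambda^n\ge\delta(z)$. Note that $|z_0-a|\ge\delta(z_0)$. In both parts we discard the indices $k$ with $3\lambda^{k-1}>\delta(z_0)$, whose number does not depend on $z$.

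(a) For $k\in\mathcal N_\beta(a,n)$, the interval $[\lambda^k,\lambda^{k-1}]$ contributes at least $c/k$ to the integral in Theorem \ref{dist}. Hence $d(z_0,z)\ge c\log n-C$.

(b) For $k\in\mathcal N_1(a,n)$, every path from $z_0$ to $z$ crosses the annulus $\{2\lambda^k\le|x-a|\le3\lambda^k\}$. By Proposition \ref{thick}, its Bergman length there is at least $c_\ve$. The overlap of these annuli is bounded in terms of $\lambda$, so $d(z_0,z)\ge cn-C$. \qed

\section{Remark on Wiener tests}\label{wiener}

One may ask whether the paths in Theorem \ref{main} can be replaced by a single integral at each boundary point. For $\zeta\in\di X$, set
\[
J(\zeta):=\int_0^r\frac{dt}{t^2\sqrt{\ell(\zeta,t)}} .
\]

\begin{cor}\label{test}
If $J(\zeta)=\infty$, then no path of finite Bergman length tends to $\zeta$. If $J(\zeta)<\infty$ and $X$ contains an open sector with vertex $\zeta$, then the bisector of the sector has finite Bergman length near $\zeta$.
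\end{cor}

\begin{proof}
If $t=|z-\zeta|$ is small, integration over $[2t,3t]$ gives $\gamma(z)\gtrsim t^{-4}/\ell(\zeta,t)$. The first statement then follows from Theorem \ref{main}.

For the second, put $\lambda_k:=1/\ell(\zeta,2^{-k})$ for large $k$. By monotonicity, $J(\zeta)<\infty$ means $\sum2^k\sqrt{\lambda_k}<\infty$. There is $\eta>0$ such that, for $z$ on the bisector near $\zeta$, we have $\kappa(z,t)=0$ when $t<\eta|z-\zeta|$. For larger $t$ we have $\kappa(z,t)\le\kappa(\zeta,(1+1/\eta)t)$. Hence $\gamma(z)\le C(1+\sum_{k\le j}16^k\lambda_k)$ when $2^{-j-1}\le|z-\zeta|\le2^{-j}$. The integral of $\sqrt{1+\gamma}$ along the bisector is therefore at most
\[
C+C\sum_j2^{-j}\sum_{k\le j}4^k\sqrt{\lambda_k}\le C+2C\sum_k2^k\sqrt{\lambda_k}<\infty.\qedhere
\]
\end{proof}

Without the sector, the capacities of the complement in annuli about $\zeta$ do not decide completeness. The first domain below is modeled on Zwonek's example \cite{Z1}.

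\begin{ex}
Fix a large integer $N$. For $j\ge4$ let $N_j:=8^jN$, and let $P_j$ be the union of $N_j$ closed disks of radius $e^{-N_j^2}$, with centers equally spaced on $\{|x|=2^{-j}\}$. By \eqref{cap} and subadditivity, $\log(1/\lc P_j)\gtrsim N_j$. Let $Q_j$ be the closed disk with center $2^{-j}$ and radius $\lc P_j$. Set
\[
\Omega_1:=B(0,\tfrac14)-\Big(\{0\}\cup\bigcup P_j\Big),\qquad\Omega_2:=B(0,\tfrac14)-\Big(\{0\}\cup\bigcup Q_j\Big).
\]
The two complements have the same capacity in each annulus $\{\frac232^{-j}\le|x|\le\frac432^{-j}\}$. For both domains, $J=\infty$ at every boundary point other than $0$.

For $\Omega_2$ we have $1/\ell(0,2^{-k})\lesssim8^{-k}$. So $J(0)<\infty$, and $\Omega_2$ is not Bergman complete by Corollary \ref{test}.

In $\Omega_1$, a path tending to $0$ meets each circle $\{|x|=2^{-j}\}$, for $j$ large, at some point $z$. Put $d_j:=\pi2^{-j}/N_j$. If $|z'-z|\le d_j$ and $t\ge3d_j$, then $\bar B(z',t)$ contains one of the disks of $P_j$. Hence $\gamma(z')\gtrsim d_j^{-4}N_j^{-2}$. The integral of $\sqrt\gamma$ along the path is therefore at least a constant times $(d_jN_j)^{-1}\asymp2^j$, for every large $j$. By Theorem \ref{main}, $\Omega_1$ is Bergman complete.
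\end{ex}

\begin{thebibliography}{99}

\bibitem{BP} A. F. Beardon and Ch. Pommerenke, \emph{The Poincar\'e metric of plane domains}, J. London Math. Soc. (2) 18 (1978).

\bibitem{B1} Z. B\l ocki, \emph{The Bergman metric and the pluricomplex Green function}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem{B2} Z. B\l ocki, \emph{Suita conjecture and the Ohsawa--Takegoshi extension theorem}, Invent. Math. 193 (2013).

\bibitem{BlP} Z. B\l ocki and P. Pflug, \emph{Hyperconvexity and Bergman completeness}, Nagoya Math. J. 151 (1998).

\bibitem{C1} B.-Y. Chen, \emph{A remark on the Bergman completeness}, Complex Variables Theory Appl. 42 (2000).

\bibitem{C2} B.-Y. Chen, \emph{Capacities, Green function and Bergman functions}, arXiv:2102.12650.

\bibitem{CX} B.-Y. Chen and Y. Xiong, \emph{Quantitative hyperconvexity and the Bergman distance}, arXiv:2610.34339.

\bibitem{CZ} B.-Y. Chen and J.-H. Zhang, \emph{The Bergman metric on a Stein manifold with a bounded plurisubharmonic function}, Trans. Amer. Math. Soc. 354 (2002).

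\bibitem{DO} K. Diederich and T. Ohsawa, \emph{An estimate for the Bergman distance on pseudoconvex domains}, Ann. of Math. (2) 141 (1995).

\bibitem{DF} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. (2) 118 (1983).

\bibitem{Ha} V. P. Havin, \emph{Approximation in the mean by analytic functions}, Soviet Math. Dokl. 9 (1968).

\bibitem{He} L. I. Hedberg, \emph{Bounded point evaluations and capacity}, J. Funct. Anal. 10 (1972).

\bibitem{Her} G. Herbort, \emph{The Bergman metric on hyperconvex domains}, Math. Z. 232 (1999).

\bibitem{JP} M. Jarnicki and P. Pflug, \emph{Invariant Distances and Metrics in Complex Analysis}, 2nd ed., de Gruyter, 2013.

\bibitem{J} P. Jucha, \emph{Bergman completeness of Zalcman type domains}, Studia Math. 163 (2004).

\bibitem{K} S. Kobayashi, \emph{Geometry of bounded domains}, Trans. Amer. Math. Soc. 92 (1959).

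\bibitem{L} N. S. Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.

\bibitem{Ma} V. Maz'ya, \emph{Sobolev Spaces}, 2nd ed., Springer, 2011.

\bibitem{PZ} P. Pflug and W. Zwonek, \emph{Logarithmic capacity and Bergman functions}, Arch. Math. (Basel) 80 (2003).

\bibitem{R} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge Univ. Press, 1995.

\bibitem{V} D. Varolin, \emph{Bergman interpolation on finite Riemann surfaces. Part II: Poincar\'e-hyperbolic case}, arXiv preprint, 2015.

\bibitem{Zh} Z. Zheng, \emph{Bergman functions on weakly uniformly perfect domains II}, arXiv:2607.14980.

\bibitem{Z1} W. Zwonek, \emph{An example concerning Bergman completeness}, Nagoya Math. J. 164 (2001).

\bibitem{Z2} W. Zwonek, \emph{Wiener's type criterion for Bergman exhaustiveness}, Bull. Polish Acad. Sci. Math. 50 (2002).

\end{thebibliography}

\end{document}
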